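\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dlog}{dlog}

\title{Forbidden singularities of Hilbert schemes of space curves}
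\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find a constraint on the local equations of the Hilbert scheme of $\PP^3$, and of the deformation space of any coherent sheaf on $\PP^3$. For an algebraically closed field $k$ of characteristic $p>0$, it has three consequences:

(1) the $k$-scheme $\Hilb(\PP^3_k)$ does not satisfy Murphy's law, even up to retraction;

(2) in every local ring $(R,\mm)$ of the Hilbert scheme over $W(k)$ at a $k$-point, $p\notin\mm^p$;

(3) if $p=2$, every closed subscheme of $\PP^3_k$ and every coherent sheaf on $\PP^3_k$ lifts to $W_2(k)$.

The proof combines a duality between equations and vector fields, the reciprocity law for Milnor $K_3$, and an explicit Steinberg symbol on truncated polynomials.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Murphy's law for space curves}
Mumford \cite{Mum} found a generically non-reduced component of the Hilbert scheme of smooth curves in $\PP^3$. Examples of this kind led to the expectation, recorded by Harris and Morrison \cite{HM}, that Hilbert schemes are as singular as they can be.

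Vakil \cite{Vak} made this precise. A \emph{singularity type} is a class of pointed schemes under the equivalence relation generated by smooth morphisms. A moduli space satisfies \emph{Murphy's law} if every singularity type of finite type over $\ZZ$ occurs on it. Vakil proved the law for the Hilbert scheme of smooth curves in projective spaces of unbounded dimension, and for the Hilbert scheme of surfaces in $\PP^4$. He asked whether it holds for the Hilbert scheme of curves in $\PP^3$. This is the borderline case, since $\Hilb(\PP^2)$ is smooth \cite{Fog}.

The law can be weakened in two ways. One can fix a base field $k$ and ask only for the singularities of the moduli space over $k$, forgetting how it sits over $\ZZ$. Following Jelisiejew \cite{Jel}, one can also ask only that each singularity occur as a retract. We show that in positive characteristic the answer to Vakil's question is negative even after both weakenings.

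Throughout, $k$ is algebraically closed of characteristic $p>0$, and $W=W(k)$ is its ring of Witt vectors. Homomorphisms and derivations of complete local rings are continuous.

\begin{definition}
A \emph{deformation ring of $\PP^3$} is a $W$-algebra of the form $R_0[[y_1,\dots,y_r]]$, where $r\ge0$ and $R_0$ is either the completed local ring of $\Hilb(\PP^3_W)$ at a $k$-point, or the versal deformation ring over $W$ of a coherent sheaf on $\PP^3_k$.
\end{definition}

The subscheme or sheaf is arbitrary. In particular the definition covers finite subschemes of $\mathbb A^3$ and triples of commuting matrices. If $R$ is a deformation ring, then $R/p$ describes deformations over $k$.

Let $z=(z_{ab})$ be a $4\times3$ matrix of variables, and let $q(z)$ be the sum of its four row products and three column products. For $2p-1$ such matrices, put
\[
h=q(z^{(1)})+\dots+q(z^{(2p-1)}),\qquad
\mathsf B_p=k[z^{(i)}_{ab}]\Big/\Big(h,\ \frac{\partial h}{\partial z^{(i)}_{ab}},\ (z^{(i)}_{ab})^p\Big).
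\]
This is an Artinian local algebra defined over $\mathbb F_p$.

\begin{theorem}[=Theorem \ref{thm:murphy}]\label{intro:murphy}
If $R$ is a deformation ring of $\PP^3$, then the $k$-algebra $\mathsf B_p$ is not a retract of $R/p$. Hence Murphy's law fails for the $k$-scheme $\Hilb(\PP^3_k)$, even up to retraction.
\end{theorem}

By Vakil's theorem, the singularity type of $\mathsf B_p$ does occur on $\Hilb(\PP^4_k)$.

\begin{remark}
By base change, the law fails over every field of positive characteristic. We do not decide whether it holds over $\mathbb C$.
\end{remark}

\subsection{Ramification and lifting}
The same method bounds the ramification of the Hilbert scheme over $\ZZ$, independently of the degree and the genus.

\begin{theorem}[=Theorem \ref{thm:ram}]\label{intro:ram}
If $(R,\mm)$ is a deformation ring of $\PP^3$, then $p\notin\mm^p$.
\end{theorem}

So no open subscheme of $\Hilb(\PP^3_\ZZ)$ other than the empty one is killed by $p$. The theorem also excludes singularity types that are regular and flat over $\ZZ$, such as that of $\ZZ[x]/(x^p-p)$ at the prime $(x)$. In characteristic two it is a lifting theorem.

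\begin{corollary}[=Corollary \ref{cor:two}]\label{intro:two}
If $p=2$, every closed subscheme of $\PP^3_k$ and every coherent sheaf on $\PP^3_k$ has a flat lift to $\PP^3_{W/4}$.
\end{corollary}

\begin{remark}
For odd $p$, a superspecial K3 surface has a line bundle such that the pair does not lift to $W/p^2$; see \cite[\S2]{Ogus}. The Fermat quartic is superspecial for $p\equiv3\pmod4$. So Corollary \ref{intro:two} has no analogue for these primes, and the exponent in Theorem \ref{intro:ram} is optimal for $p=3$.
\end{remark}

\subsection{A constraint on the equations}
Let $P=W[[t_1,\dots,t_n]]$ and $\partial_m=\partial/\partial t_m$. Let $\varphi$ be the lift of Frobenius to $P$ with $\varphi(t_m)=t_m^p$, and let
\[
\delta(f)=\frac{\varphi(f)-f^p}{p}
\]
be the associated $p$-derivation \cite{Joy,Bui}. Both theorems follow from the fact that the $p$-derivative of an equation is controlled by its ordinary derivatives.

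\begin{definition}\label{def:controlled}
An ideal $I\subset P$ is \emph{$\delta$-controlled} if for every $e\in I$ there is a $W$-linear derivation $\xi$ of $P$ such that
\begin{enumerate}
\item $\xi(I)\subset (p)+I+(\partial_1e,\dots,\partial_ne)$, and
\item $\delta(e)\in(p)+I+(\xi^j\partial_me:1\le m\le n,\ 0\le j\le p-2)$.
\end{enumerate}
\end{definition}

\begin{theorem}[=Corollary \ref{cor:all}]\label{intro:controlled}
Let $R$ be a deformation ring of $\PP^3$. After adjoining power series variables to $R$, there is a presentation $R=P/I$ with $I$ $\delta$-controlled.
\end{theorem}

We first reduce to a smooth curve $C$, with normal bundle $N$. Let $D$ be the intersection of $C$ with the four coordinate planes. The dual of the obstruction space $H^1(N)$ is $H^0(N(-D))$, so each equation determines a vector field that fixes $D$. In characteristic $p$ this vector field has a flow, defined modulo the $p$-th power of the time variable.

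The coordinates of the points of $D$ satisfy a relation in $K_2$. Off the Hilbert scheme this relation acquires error terms, one for each equation. We pull the relation back along the flow and apply a Steinberg symbol. The points of $D$ contribute nothing, and the error terms add up to $\delta(e)$.

\subsection{Related work}
The duality above is the infinitesimal form of Tyurin's observation that restriction from a Fano threefold to an anticanonical surface is Lagrangian; see \cite{DT}, and \cite{Cle} for curves on Calabi--Yau threefolds. Refining a Lagrangian condition to a relation in $K_2$ is familiar from character varieties of $3$-manifolds \cite{CCGLS}.

Our symbol is a truncation of the explicit syntomic regulator of Kato \cite{Kato}. For $p=2$ it reflects van der Kallen's computation of $K_2$ of dual numbers \cite{vdK71}. Its Steinberg relation involves Kontsevich's $1\frac12$-logarithm \cite{Kon}, which \"Unver \cite{Unv} has extended to triples of functions on a curve.

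The reduction to smooth curves follows the techniques of liaison theory \cite{Klp,MDP}. The algebra $\mathsf B_p$ exploits a missing divided power, as does Koblitz's example in \cite[\S3]{BO}.

\section{A symbol on truncated polynomials}\label{sec:symbol}
\subsection{$p$-derivations}
The following rules are immediate from the definition of $\delta$:
\begin{equation}\label{eq:rules}
\begin{gathered}
\delta(a+b)\equiv\delta(a)+\delta(b)\pmod{ab},\\
\delta(ab)\equiv a^p\delta(b)+b^p\delta(a),\qquad
\delta(a+pb)\equiv\delta(a)+b^p\pmod p.
\end{gathered}
\end{equation}
For a unit $a$, put $\ell(a)=\delta(a)/a^p\bmod p$. Then $\ell(ab)=\ell(a)+\ell(b)$. If $e$ lies in the maximal ideal of $P$ and $w\in P$, then \eqref{eq:rules} gives
\begin{equation}\label{eq:ell}
\ell(1+ew)\equiv\delta(e)\,w^p\pmod{(p,e)}.
\end{equation}

\subsection{The symbol}
Let $O=P_{(p)}$, a discrete valuation ring with residue field $K=\Frac(P/p)$. The maps $\varphi$ and $\delta$ extend to $O$, and $\ell$ extends to $O^\times$.

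Write a unit of $O[s]/(s^p)$ as $u=u_0(1+\eta)$ with $u_0\in O^\times$ and $\eta\in(s)$. Let $u_1\in K$ be the coefficient of $s$ in $\eta$, and put
\[
\Log u=\sum_{i=1}^{p-1}\frac{(-1)^{i-1}}{i}\eta^i\in sK[s]/(s^p).
\]
This is the reduction of the usual logarithm of $1+\eta$ in $O[1/p][s]/(s^p)$, so $\Log$ is a homomorphism. Denote by $[s^{p-1}]$ the coefficient of $s^{p-1}$.

\begin{definition}
For units $u,v$ of $O[s]/(s^p)$, set
\[
\tau(u,v)=\ell(u_0)v_1^p-\ell(v_0)u_1^p+[s^{p-1}]\big(\Log v\cdot\partial_s\Log u\big)\in K.
\]
\end{definition}

If $u$ and $v$ are units of $P[s]/(s^p)$, then every quantity in this formula has coefficients in $P/p$.

\begin{lemma}\label{lem:steinberg}
The pairing $\tau$ is bimultiplicative, and $\tau(u,v)=0$ if $u+v=1$.
\end{lemma}
\begin{proof}
The first claim holds because $\ell(u_0)$, $u_1^p$ and $\Log u$ are homomorphisms in $u$.

Suppose $u=u_0+\eta$ and $v=v_0-\eta$, where $u_0+v_0=1$ and $\eta=cs+\cdots$ is a polynomial without constant term. In $K$ we have
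\[
E:=\delta(u_0)+\delta(v_0)=\frac{(u_0+v_0)^p-u_0^p-v_0^p}{p}
=\sum_{i=1}^{p-1}\frac{(-1)^{i-1}}{i}u_0^iv_0^{p-i}.
\]
Since $u_1=c/u_0$ and $v_1=-c/v_0$, the first two terms of $\tau(u,v)$ add up to $-c^pE/(u_0v_0)^p$. The third term is
\[
[s^{p-1}]\Big(-\sum_{i=1}^{p-1}\frac{\eta^i}{i\,v_0^i}\Big)\Big(\sum_{j\ge0}\frac{(-1)^j\eta^j}{u_0^{j+1}}\Big)\partial_s\eta.
\]
Now $[s^{p-1}]\,\eta^m\partial_s\eta$ equals $c^p$ for $m=p-1$, and it vanishes for $m\ge p$. It also vanishes for $m<p-1$, because then $\eta^m\partial_s\eta$ is a derivative. Only the pairs with $i+j=p-1$ contribute, and their sum is
\[
c^p\sum_{i=1}^{p-1}\frac{(-1)^{i-1}}{i\,u_0^{p-i}v_0^i}=\frac{c^pE}{(u_0v_0)^p}.\qedhere
\]
\end{proof}

We need two results of van der Kallen.

\begin{theorem}[\cite{vdK76,vdK77}]\label{thm:vdk}
Let $S$ be a local ring.
\begin{enumerate}
\item If $S$ is regular of dimension two, then $K_2(S)\to K_2(\Frac S)$ is injective.
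\item If the residue field of $S$ is infinite, then $K_2(S)$ is the quotient of $S^\times\otimes S^\times$ by the elements $u\otimes(1-u)$ with $u,1-u\in S^\times$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:symbol}
Let $u_\alpha,v_\alpha$ be units of $P[[s]]$ and let $n_\alpha\in\ZZ$. If $\sum n_\alpha\{u_\alpha,v_\alpha\}=0$ in $K_2(\Frac P[[s]])$, then $\sum n_\alpha\tau(u_\alpha,v_\alpha)=0$ in $P/p$.
\end{corollary}
\begin{proof}
The localization $S$ of $P[[s]]$ at $(p,s)$ is regular of dimension two, its residue field $K$ is infinite, and $S/(s^p)=O[s]/(s^p)$. By Theorem \ref{thm:vdk} the relation holds in $K_2(S)$, and by Lemma \ref{lem:steinberg} the pairing $\tau$ defines a homomorphism $K_2(S)\to K$. Finally, $P/p$ injects into $K$.
\end{proof}

\section{Equations at a smooth curve}\label{sec:curves}
Let $C\subset\PP^3_k$ be a smooth connected curve of genus $g$, and let $R_C$ be the completed local ring of $\Hilb(\PP^3_W)$ at $[C]$. This section proves the following.

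\begin{theorem}\label{thm:curves}
For every $r\ge0$ there is a presentation $R_C[[y_1,\dots,y_r]]=P/I$ with $I$ $\delta$-controlled.
\end{theorem}

\subsection{A presentation}
After a change of coordinates, the four coordinate planes cut $C$ transversally in disjoint divisors $D_0,\dots,D_3$. Put $D=\sum D_i$. The affine coordinates $x_1,x_2,x_3$ restrict to functions on $C$ with $\operatorname{div}x_i=D_i-D_0$.

Since $\deg D\ge4$, the pointed curve $(C,D)$ has no infinitesimal automorphisms. It therefore has a universal deformation over a power series ring $P_0$ over $W$, and this deformation is a projective curve. Put
\[
P=P_0[[v_1,v_2,v_3,y_1,\dots,y_r]]=W[[t_1,\dots,t_n]].
\]
Let $\mathcal C\to\Spec P$ be the pulled back family. We keep the notation $D_i$ and $D$ for the unions of its marked sections. The Kodaira--Spencer classes of the $\partial_m$ generate $H^1(\mathcal C,T_{\mathcal C/P}(-D))$.

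Choose distinct points $b_{il}\in C\setminus D$, for $1\le i\le3$ and $1\le l\le g$, such that $H^0(\omega_C(-\sum_lb_{il}))=0$ for each $i$. Extend them to sections $B_{il}$ defined over $P_0$. The line bundle
\[
\mathcal M_i=\OO_{\mathcal C}\Big(D_0-D_i+\sum_lB_{il}\Big)
\]
restricts on $C$ to a bundle isomorphic to $\OO(\sum_lb_{il})$, which has $h^0=1$ and $h^1=0$. So $H^0(\mathcal M_i)$ is free of rank one, and its formation commutes with base change.

Choose a generator $f_i^0$, defined over $P_0$, which restricts to $x_i$ on $C$ when viewed as a rational function. Put $f_i=(1+v_i)f_i^0$. As a section of $\mathcal M_i$, it has a zero scheme that is finite \'etale over $P$. Hence
\begin{equation}\label{eq:div}
\operatorname{div}f_i=D_i-D_0+\sum_l(A_{il}-B_{il})
\end{equation}
for sections $A_{il}$ through $b_{il}$. Let $\zeta_{il}$ be a local equation of $B_{il}$ near $b_{il}$, and set
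\[
e_{il}=\zeta_{il}(A_{il})\in P,\qquad I=(e_{il})_{i,l}.
\]

\begin{lemma}\label{lem:presentation}
We have $P/I\cong R_C[[y_1,\dots,y_r]]$, and the universal curve is embedded by $(1:f_1:f_2:f_3)$.
\end{lemma}
\begin{proof}
We may assume $r=0$. Modulo $I$ the sections $A_{il}$ and $B_{il}$ coincide. So $1,f_1,f_2,f_3$ become sections of $\OO(D_0)$ with divisors $D_0,\dots,D_3$, and they define an embedded deformation of $C$.

Conversely, take an embedded deformation over an Artinian ring $S$. Its intersections with the coordinate planes make it a deformation of $(C,D)$, classified by a unique map $P_0\to S$. The coordinate $x_i$ generates $H^0(\mathcal M_i\otimes S)$, and as such it has zero scheme $\sum_lB_{il}$. So $A_{il}=B_{il}$ over $S$, and $x_i=(1+v_i)f_i^0$ for a unique $v_i\in\mm_S$. The two constructions are mutually inverse.
\end{proof}

Put $f_0=1$. A \emph{boundary coordinate} is the value of $f_j/f_{j'}$ along a section in $D_i$, where $j,j'\ne i$. These are units of $P$. Modulo $I$, they are the coordinates of the points where the universal curve meets the coordinate planes.

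\subsection{Reciprocity}
Let $Y$ be a smooth projective curve over a field $F$. A closed point $x\in Y$ has a tame symbol $\partial_x:K_3^M(F(Y))\to K_2(F(x))$. It kills symbols of units at $x$, and $\partial_x\{\pi,u,v\}=\{u(x),v(x)\}$ for a uniformizer $\pi$ and units $u,v$.

\begin{theorem}[{\cite{Sus}; \cite[Proposition 7.4.4]{GS}}]\label{thm:suslin}
The map
\[
\sum_xN_{F(x)/F}\circ\partial_x:K_3^M(F(Y))\to K_2(F)
\]
is zero.
\end{theorem}

For $i\in\{1,2,3\}$, let $(i,i',i'')$ be the cyclic permutation of $(1,2,3)$ that starts with $i$.

\begin{lemma}\label{lem:reciprocity}
In $K_2(\Frac P)$ we have
\[
\Sigma+\sum_{i,l}\Big(\{f_{i'}(A_{il}),f_{i''}(A_{il})\}-\{f_{i'}(B_{il}),f_{i''}(B_{il})\}\Big)=0,
\]
where $\Sigma$ is an integral combination of symbols whose entries are boundary coordinates or $-1$. All the entries are units of $P$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:suslin} to $\{f_1,f_2,f_3\}$ on the generic fiber of $\mathcal C$. By \eqref{eq:div} only rational points contribute.

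The symbol equals $\{f_i,f_{i'},f_{i''}\}$, and $f_{i'},f_{i''}$ are units on $\mathcal C$ near $b_{il}$. This gives the terms at $A_{il}$ and $B_{il}$. (If these sections coincide, the two terms cancel and the tame symbol is zero.) A section in $D_i$ with $i\ge1$ contributes the symbol of the values of $f_{i'}$ and $f_{i''}$.

For a section in $D_0$, write $f_2=f_1a$ and $f_3=f_1b$, and expand using $\{f_1,f_1\}=\{f_1,-1\}$. The tame symbol is then a combination of symbols in $-1$ and the values of $a$ and $b$.
\end{proof}

\subsection{From equations to vector fields}
Fix an element $e=\sum c_{il}e_{il}$ of $I$, and put
\[
J=(p)+I+(\partial_1e,\dots,\partial_ne).
\]
For $j\ne i$, let $w_{jil}\in P$ be the value of $\dlog f_j/d\zeta_{il}$ along $B_{il}$, where differentials are relative to $P$. Then
\begin{equation}\label{eq:taylor}
f_j(A_{il})=f_j(B_{il})\,(1+e_{il}w)\quad\text{for some }w\equiv w_{jil}\pmod I.
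\end{equation}
For a derivation $\xi$ of $P$, write $\nu_{jil}=\xi(f_j(B_{il}))/f_j(B_{il})$.

\begin{proposition}\label{prop:field}
There is a $W$-linear derivation $\xi$ of $P$ such that
\begin{enumerate}
\item $\xi(I)\subset J$;
\item $\xi(a)\in J$ for every boundary coordinate $a$;
\item $w_{i'il}\,\nu_{i''il}-w_{i''il}\,\nu_{i'il}\equiv c_{il}\pmod J$ for all $i,l$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume $J\ne P$. Put $S=P/J$, and let $C_S\subset\PP^3_S$ be the base change of the universal curve. Denote its relative canonical, relative tangent and normal bundles by $\omega$, $T$ and $N$. Let $\theta_i=\dlog x_i\in H^0(\omega(D))$.

By the choice of the points $b_{il}$, there is a unique $\alpha_i\in H^0(\omega)$ whose value along $B_{il}$ is $c_{il}\,d\zeta_{il}$ for every $l$. We claim that
\begin{equation}\label{eq:syzygy}
\alpha_1\theta_1+\alpha_2\theta_2+\alpha_3\theta_3=0\quad\text{in }H^0(\omega^{\otimes2}(D)).
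\end{equation}
This module is the dual of the free module $H^1(T(-D))$. So it suffices to pair the left side with the Kodaira--Spencer class $\kappa_m$ of each $\partial_m$.

On the members of an open cover of $\mathcal C$, lift $\partial_m$ to vector fields $V_\beta$ that are tangent to $D$ and to all the $B_{il}$. Then $\kappa_m$ is represented by $V_\beta-V_\gamma$. Its product with $\theta_i$ is represented by the differences of the functions $V_\beta(f_i)/f_i$, reduced modulo $J$.

Near $b_{il}$, the function $f_i$ is a unit times $(\zeta_{il}-e_{il})/\zeta_{il}$. Hence, modulo $J$, the function $V_\beta(f_i)/f_i$ has principal part $-(\partial_me_{il})/\zeta_{il}$ along $B_{il}$, and it has no other poles. By the residue description of Serre duality, up to an overall sign,
\[
\Big\langle\kappa_m,\sum_i\alpha_i\theta_i\Big\rangle=\sum_{i,l}c_{il}\,\partial_me_{il}=\partial_me=0\quad\text{in }S.
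\]
This proves \eqref{eq:syzygy}.

The vector fields $x_i\partial/\partial x_i$ trivialize the logarithmic tangent bundle of $\PP^3$ along the coordinate planes. Since $C_S$ is transversal to these planes, there is an exact sequence of vector bundles
\[
0\to T(-D)\xrightarrow{\ \theta\ }\OO^{\oplus3}\to N\to0.
\]
The Koszul complex of the nowhere vanishing section $\theta=(\theta_1,\theta_2,\theta_3)$ is exact. So the cross product
\[
\nu\mapsto(\theta_{i'}\nu_{i''}-\theta_{i''}\nu_{i'})_i
\]
identifies $N(-D)$ with the kernel of $\theta:\omega^{\oplus3}\to\omega^{\otimes2}(D)$. By \eqref{eq:syzygy}, the triple $(\alpha_i)$ comes from a section $\nu\in H^0(N(-D))$.

As a section of $N$, it defines an embedded deformation of $C_S$ over the dual numbers $S[\varepsilon]$. By Lemma \ref{lem:presentation}, this deformation is induced by a homomorphism $P/I\to S[\varepsilon]$ of the form $f\mapsto f+\varepsilon\bar\xi(f)$, where $\bar\xi$ is a derivation. Lift $\bar\xi$ to a derivation $\xi$ of $P$ by lifting its values on the $t_m$. Then (1) holds.

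Along any section of the universal curve, $\nu$ is the normal component of the $\bar\xi$-derivative of that section. For a section in $D$ this derivative is tangent to a coordinate plane, and its normal component is zero. It therefore vanishes by transversality, which gives (2). For the section $B_{il}$ we find that the left side of (3) is the value of $\alpha_i/d\zeta_{il}$, which is $c_{il}$.
\end{proof}

\subsection{The truncated flow}
\begin{proof}[Proof of Theorem \ref{thm:curves}]
Take $e\in I$ and $\xi$ as in Proposition \ref{prop:field}. Condition (1) of Definition \ref{def:controlled} holds. For condition (2), put
\[
J_d=(p)+I+(\xi^j\partial_me:1\le m\le n,\ 0\le j\le d),\qquad J'=J_{p-2}.
\]
Then $J_0=J$ and $\xi(J_d)\subset J_{d+1}$. So for $1\le j\le p-1$, the operator $\xi^j$ maps $I$ and all boundary coordinates into $J'$.

Define a $W$-algebra homomorphism $\rho:P\to P[[s]]$ by $\rho(t_m)=\sum_{j<p}s^j\xi^j(t_m)/j!$. It is injective, because setting $s=0$ gives a left inverse. By the Leibniz rule,
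\[
\rho(f)\equiv\sum_{j=0}^{p-1}\frac{s^j}{j!}\xi^j(f)\pmod{s^p}\qquad\text{for all }f\in P.
\]
Thus, modulo $(J',s^p)$, the map $\rho$ kills $I$ and fixes every boundary coordinate.

Apply $\rho$ to the relation of Lemma \ref{lem:reciprocity}, then apply $\tau$ using Corollary \ref{cor:symbol}, and reduce modulo $J'$. If $u$ is the image of an entry of $\Sigma$, then $u$ is independent of $s$ modulo $(J',s^p)$, so $u_1$ and $\Log u$ vanish modulo $J'$. Hence $\Sigma$ contributes zero.

The units $\rho f_j(A_{il})$ and $\rho f_j(B_{il})$ agree modulo $(J',s^p)$. So modulo $J'$ they have the same $\Log$, and both have $u_1=\nu_{jil}$. Their constant terms are $f_j(A_{il})$ and $f_j(B_{il})$. By \eqref{eq:ell} and \eqref{eq:taylor},
\[
\ell(f_j(A_{il}))-\ell(f_j(B_{il}))\equiv\delta(e_{il})\,w_{jil}^p\pmod{J'}.
\]
The pair of symbols with index $(i,l)$ therefore contributes
\[
\delta(e_{il})\big(w_{i'il}\,\nu_{i''il}-w_{i''il}\,\nu_{i'il}\big)^p\equiv\delta(e_{il})\,c_{il}^p\pmod{J'}.
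\]
We conclude that $\sum c_{il}^p\,\delta(e_{il})\in J'$. By \eqref{eq:rules}, this sum is congruent to $\delta(e)$ modulo $(p)+I$.
\end{proof}

\section{From sheaves to smooth curves}\label{sec:reduction}
\subsection{The setup}
We consider deformation functors on Artinian local $W$-algebras with residue field $k$. Call two complete local $W$-algebras \emph{stably isomorphic} if they become isomorphic after adjoining power series variables to each. All the functors below have hulls, and a smooth morphism between two of them makes their hulls stably isomorphic \cite{Sch}.

\begin{proposition}\label{prop:reduction}
Every deformation ring of $\PP^3$ is stably isomorphic to $R_C$ for some smooth connected curve $C\subset\PP^3_k$.
\end{proposition}

We repeatedly use the local criterion of flatness: a map between flat families of sheaves that is injective on the closed fiber is injective and has flat cokernel.

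\subsection{Three comparisons}
\begin{lemma}\label{lem:ideal}
Let $Z\subsetneq\PP^3_k$ be a closed subscheme. The morphism from the functor of embedded deformations of $Z$ to $\Def(\mathcal I_Z)$ is smooth.
\end{lemma}
\begin{proof}
The sheaf $\mathcal I_Z$ is invertible on an open set $U$ whose complement has codimension at least two. A flat deformation $\mathcal I$ over $S$ is a perfect complex. Its determinant \cite{KM} is a line bundle which agrees with $\mathcal I$ on $U_S$, and it is isomorphic to $\OO(-d)$ for some $d$. By the depth condition,
\[
\Hom(\mathcal I,\OO)=H^0(U_S,(\det\mathcal I)^{-1})=H^0(\PP^3_S,(\det\mathcal I)^{-1}).
\]
Sections of $\OO(d)$ lift along any surjection of base rings. So when $\mathcal I$ lifts, an inclusion $\mathcal I\to\OO$ lifts with it.
\end{proof}

\begin{lemma}\label{lem:syzygy}
Let $0\to\mathcal G\to\mathcal E\to\mathcal F\to0$ be exact, with $\mathcal E=\OO(-m)^{\oplus a}$. Suppose $H^1(\mathcal F(m))=H^1(\mathcal F(m-4))=0$. Then the deformation rings of $\mathcal F$ and $\mathcal G$ are stably isomorphic.
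\end{lemma}
\begin{proof}
The functor of deformations of the quotient $\mathcal E\to\mathcal F$ is smooth over $\Def(\mathcal F)$, because $\Ext^1(\mathcal E,\mathcal F)=0$. It is also smooth over $\Def(\mathcal G)$. Indeed, the obstruction to lifting the inclusion of $\mathcal G$ lies in
\[
\Ext^1(\mathcal G,\mathcal E)\cong\Ext^2(\mathcal F,\mathcal E)\cong\big(H^1(\mathcal F(m-4))^\vee\big)^{\oplus a}=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:bourbaki}
The deformation ring of a vector bundle $\mathcal G$ on $\PP^3_k$ is stably isomorphic to $R_C$ for some smooth connected curve $C$.
\end{lemma}
\begin{proof}
Let $a$ be the rank. If $a\le1$ the ring is $W$, and we take $C$ to be a line.

Otherwise take $m\gg0$, and put $\mathcal E=\OO(-m)^{\oplus(a-1)}$. The sections of $\mathcal G(m)$ generate its $1$-jets at every point. So, in any characteristic, a general map $\mathcal E\to\mathcal G$ drops rank along a smooth curve $C$ \cite{Kle}, and there is an exact sequence
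\[
0\to\mathcal E\to\mathcal G\to\mathcal I_C(c)\to0,\qquad c=c_1(\mathcal G)+(a-1)m.
\]
For large $m$ the curve is nonempty, since its degree is $c_2(\mathcal G(m))>0$. It is connected, since $H^1(\mathcal I_C)=H^1(\mathcal G(-c))=0$.

Consider deformations of $\mathcal G$ together with the map from $\mathcal E$. This functor is smooth over $\Def(\mathcal G)$, because $H^1(\mathcal G(m))=0$. It is also smooth over $\Def(\mathcal I_C(c))$. Indeed, the obstruction to lifting the extension class lies in $\Ext^2(\mathcal I_C(c),\mathcal E)$, which is dual to a sum of copies of
\[
H^1(\mathcal I_C(c+m-4))=H^1(\mathcal G(m-4))=0.
\]
Now apply Lemma \ref{lem:ideal} to $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
The subscheme $\PP^3$ itself has deformation ring $W$. So by Lemma \ref{lem:ideal} it suffices to treat a coherent sheaf. Applying Lemma \ref{lem:syzygy} three times, with $m$ large each time, replaces the sheaf by a third syzygy. That is a vector bundle, so Lemma \ref{lem:bourbaki} applies.
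\end{proof}

Together with Theorem \ref{thm:curves}, this gives Theorem \ref{intro:controlled}.

\begin{corollary}\label{cor:all}
If $R$ is a deformation ring of $\PP^3$, then some power series ring over $R$ has a presentation $P/I$ with $I$ $\delta$-controlled.
\end{corollary}

\section{Forbidden singularities}\label{sec:forbidden}
\subsection{Mixed characteristic}
\begin{theorem}\label{thm:ram}
If $(R,\mm)$ is a deformation ring of $\PP^3$, then $p\notin\mm^p$.
\end{theorem}
\begin{proof}
Suppose $p\in\mm^p$. This remains true after adjoining variables, so we may assume that $R=P/I$ with $I$ $\delta$-controlled. Then $I$ contains an element $e=p-f$ with $f\in\mm_P^p$.

The constant term of $e$ lies in $p+p^2W$, so $\delta(e)$ is a unit. On the other hand, a derivation lowers the $\mm_P$-adic order by at most one. So $\xi^j\partial_me\in\mm_P$ for every $\xi$ and every $j\le p-2$. This contradicts Definition \ref{def:controlled}(2).
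\end{proof}

\begin{corollary}\label{cor:two}
If $p=2$, every closed subscheme of $\PP^3_k$ and every coherent sheaf on $\PP^3_k$ has a flat lift to $\PP^3_{W/4}$. In particular, any three commuting matrices over $k$ lift to commuting matrices over $W/4$.
\end{corollary}
\begin{proof}
Let $(R,\mm)$ be the deformation ring. By Theorem \ref{thm:ram} there is a basis $2,a_1,\dots,a_d$ of $\mm/\mm^2$. The quotient $R/(\mm^2,a_1,\dots,a_d)$ is $W/4$, and the versal family restricts to a lift over it. A commuting triple is the same as a sheaf of finite length on $\mathbb A^3$ with a basis of its sections.
\end{proof}

\subsection{Equal characteristic}
We now extract a condition that involves only $R/p$. For a polynomial $f$ over $\ZZ$ in variables $z=(z_\alpha)$, put $\delta f=(f(z^p)-f(z)^p)/p\in\ZZ[z]$.

\begin{proposition}\label{prop:power}
Let $R$ be a deformation ring of $\PP^3$, and let $f\in\ZZ[z]$. Suppose $a=(a_\alpha)$ is a tuple in $R/p$ at which $f$ and all its first partial derivatives vanish. Then $(\delta f)(a)$ is a $p$-th power in $R/p$.
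\end{proposition}
\begin{proof}
Since $R/p$ is a retract of any power series ring over it, we may assume that $R=P/I$ with $I$ $\delta$-controlled. Lift $a$ to a tuple $\tilde a$ in $P$, and write $f(\tilde a)=e+pb$ with $e\in I$.

By the chain rule, every $\partial_me$ lies in $(p)+I$. So the derivation $\xi$ of Definition \ref{def:controlled} preserves $(p)+I$, and hence $\delta(e)\in(p)+I$. By \eqref{eq:rules}, the image of $\delta(f(\tilde a))$ in $R/p$ is $b^p$.

Next, expand $\varphi(f(\tilde a))=f(\tilde a^p+p\,\delta(\tilde a))$ to first order. This gives
\[
\delta(f(\tilde a))\equiv(\delta f)(\tilde a)+\sum_\alpha\frac{\partial f}{\partial z_\alpha}(\tilde a)^p\,\delta(\tilde a_\alpha)\pmod p.
\]
The sum vanishes in $R/p$, so $(\delta f)(a)=b^p$.
\end{proof}

\subsection{The example}
Recall the polynomials $q$ and $h$ and the algebra $\mathsf B_p$ from the introduction.

\begin{lemma}\label{lem:example}
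The image of $\delta h$ in $\mathsf B_p$ is not a $p$-th power.
\end{lemma}
\begin{proof}
The $p$-th powers in $\mathsf B_p$ are the constants. We construct a linear functional on $\mathsf B_p$ that kills $1$ but not $\delta h$.

Write $q=\sum_{a=1}^4r_a+\sum_{b=1}^3c_b$, where $r_a=\prod_bz_{ab}$ and $c_b=\prod_az_{ab}$. Define $\lambda:\ZZ[z_{ab}]\to\ZZ$ by $\lambda(r_a)=1$ and $\lambda(c_b)=-1$, and let it vanish on all other monomials. For a monomial $\mu$ we have
\[
\mu\,\frac{\partial q}{\partial z_{ab}}=\frac{\mu r_a}{z_{ab}}+\frac{\mu c_b}{z_{ab}}.
\]
Each term on the right is one of the seven monomials of $q$ exactly when $\mu=z_{ab}$. So $\lambda$ kills the ideal generated by the partial derivatives of $q$. Moreover $\lambda(q)=4-3=1$, and none of the seven monomials divides another. Hence
\begin{equation}\label{eq:lambda}
\lambda(qf)=f(0)\qquad\text{for all }f.
\end{equation}

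For $S\subset\{1,\dots,2p-1\}$, let $\lambda_S$ be the tensor product of $\lambda$ in the variables $z^{(i)}$ with $i\in S$ and evaluation at zero in the other variables. Put
\[
\Lambda=\sum_{|S|=p}\lambda_S.
\]
This functional kills $1$. It also kills the ideal generated by the partial derivatives of $h$ and the $p$-th powers of the variables. By \eqref{eq:lambda} we have $\lambda_S(hf)=\sum_{i\in S}\lambda_{S\setminus\{i\}}(f)$. Each set of size $p-1$ lies in exactly $p$ sets of size $p$, so
\[
\Lambda(hf)=p\sum_{|T|=p-1}\lambda_T(f).
\]
Thus $\Lambda$ induces a $k$-linear functional on $\mathsf B_p$.

The same recursion gives $\lambda_S(h^p)=p!$ when $|S|=p$, while $\lambda_S(h(z^p))=0$. By the theorems of Wilson and Lucas,
\[
\Lambda(\delta h)=-(p-1)!\binom{2p-1}{p}\equiv1\pmod p.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:murphy}
If $R$ is a deformation ring of $\PP^3$, then the $k$-algebra $\mathsf B_p$ is not a retract of $R/p$. Hence Murphy's law fails for the $k$-scheme $\Hilb(\PP^3_k)$, even up to retraction.
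\end{theorem}
\begin{proof}
Suppose $\iota:\mathsf B_p\to R/p$ has a left inverse. The polynomial $h$ and its partial derivatives vanish at the images of the variables. By Proposition \ref{prop:power}, the element $\iota(\delta h)$ is a $p$-th power. Applying the left inverse contradicts Lemma \ref{lem:example}.

Finally, suppose a singularity of the same type as $\Spec\mathsf B_p$ were a retract of an open subscheme of $\Hilb(\PP^3_k)$. Pass to a closed point, complete, and adjoin variables. This exhibits a power series ring over $\mathsf B_p$, and hence $\mathsf B_p$ itself, as a retract of $R/p$ for a deformation ring $R$ of $\PP^3$.
\end{proof}

\end{document}
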